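\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{dfn*}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Cc}{\mathcal{C}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Plenty of room to turn in five dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the sufficiently spread-out Laplacian-$\alpha$ random walk on $\Z^d$ converges to Brownian motion for every $d\ge5$ and every $\alpha\in[0,1]$, that is, on the whole range from the smart kinetic walk to loop-erased random walk. The same holds for every $\alpha>1$ once $d\ge 4+100\alpha(\alpha-1)$.
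\end{abstract}

\section{Introduction}

The Laplacian-$\alpha$ random walk \cite{LEP} is a self-avoiding path that grows from its tip, weighting each possible step by the $\alpha$-th power of a harmonic function vanishing on the path. The basic problem is to find its scaling limit.

Three cases are understood, each for a special reason. For $\alpha=1$ the walk is loop-erased random walk \cite{L87}, whose limit is Brownian motion for $d\ge5$ \cite{L80} and $\mathrm{SLE}_2$ for $d=2$ \cite{LSW}. For $\alpha=0$ it is the smart kinetic walk, which on the hexagonal lattice is a percolation interface (see \cite{Ke}). For $\alpha=\infty$, Kozma and Yadin \cite{KY} showed by a reflection argument that on $\Z^2$ it runs straight along an axis. For other exponents there are Lawler's heuristics \cite{L06} and a recent field theory \cite{PSW}. To our knowledge no scaling limit has been established on $\Z^d$, $d\ge2$, for any finite $\alpha\neq1$.

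Above four dimensions one expects Brownian motion, as for the uniform self-avoiding walk \cite{HS}. But the interaction here has infinite range, and the step-by-step normalization destroys the repulsion inequalities that drive the lace expansion. The expansion of \cite{HH} for self-interacting walks needs estimates that are uniform in the past, whereas our walk can be forced down a corridor of its own making. Nor is there an explicit stationary law, as there is for the myopic walk \cite{HTV}.

We work on the usual spread-out lattice, scaled so that steps have size one. Its vertex set is $L^{-1}\Z^d$, and $x\sim y$ when $0<|x-y|_\infty\le1$. For a finite set $A$, let $e_A(x)$ be the probability that random walk on this graph, started at $x$, never visits $A$. As in \cite{L06}, the target is at infinity.

\begin{dfn*}[Laplacian-$\alpha$ random walk]
Let $x\in A$ have a neighbor at which $e_A>0$. The walk with past $A$ and tip $x$ starts at $\gamma_0=x$. Given $\gamma[0,n]$, it steps to $y\sim\gamma_n$ with probability proportional to $e_{A\cup\gamma[0,n]}(y)^\alpha$, where $0^0=0$. When $A=\{x\}$ we call it the \emph{fresh} walk.
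\end{dfn*}

\begin{thm}\label{main}
Let $d\ge5$, and let $\alpha\ge0$ satisfy $\alpha(\alpha-1)\le(d-4)/100$. There are $L_0$ and $c>0$ such that for every integer $L\ge L_0$ the following holds for the fresh walk from $0$. For some $\sigma>0$, the processes $(n^{-1/2}\gamma_{\lfloor nt\rfloor})_{t\ge0}$ converge in law, locally uniformly, to $\sigma$ times a standard Brownian motion. Moreover,
\[
\E|\gamma_n|^2=d\sigma^2n+O(n^{1-c}).
\]
\end{thm}

The danger is collapse. While its past is sparse, the walk forgets it quickly and diffuses. Sooner or later, however, it makes a dense droplet by accident, and we must show that droplets do not feed themselves. Escape from a given point of a large droplet is polynomially unlikely, so we compare the number of opportunities with the price of each.

To do so we put an electric charge at each new point of the path, just large enough to keep the potential on the path above one. The kernel decays slightly more slowly than Newton's. A droplet must carry a large total charge. On the other hand, a charge of relative size $\mu$ gives the walk a chance of about $\mu^p$ to escape for good. For $\alpha\le1$ the exponent $p$ is arbitrarily close to $1$. Its growth for $\alpha>1$ is the source of the condition in the theorem.

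\subsection{Generalizations and speculations}
We expect the theorem to hold for all $\alpha\ge0$, all $d\ge5$ and nearest-neighbor steps, but we do not prove this. Large $L$ starts our induction, and it also keeps a few strands of the path from sealing off a corridor. The constant $100$ is not optimized.

\subsection{Acknowledgements}
The induction on the time horizon, with couplings started at times when the past is locally sparse, follows Elboim and Sly \cite{ES}. The closest work is that of Elboim and Kozma \cite{EK} on weakly once-reinforced walk in $d\ge6$, which also uses capacity to exclude heavy regions. In both papers the interaction is local. The binary tree in Lemma \ref{close} is a standard percolation device, as in \cite{G}.

\section{Proof}

\subsection*{Notation.}
Constants $c,C$ depend on $d$, $\alpha$ and any exponents that have been fixed, but never on $L$ or on the time horizon. We always take $L$ large.

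We use the standard Green function, heat kernel and Harnack estimates for random walk \cite[Chapters 2, 4, 6]{LL}. They are uniform in $L$, since the step laws are discretizations of one bounded density. In particular, $G(x,y)\le CL^{-d}(1+|x-y|)^{2-d}$ for $x\ne y$. If $u$ is harmonic and $|u|\le1$ on $B(x,t)$, then
\begin{equation}\label{taylor}
u(x+y)=u(x)+v\cdot y+Q(y)+O\big((1+|y|)^3t^{-3}\big),\qquad |y|\le t/2,
\end{equation}
where $|v|\le C/t$ and $Q$ is a traceless quadratic form of norm at most $C/t^2$. The \emph{mass} of a subharmonic function $u\ge0$ is $m=L^{-d}(P-1)u$, where $P$ is the transition operator. It satisfies $m(B(z,r))\le Cr^{d-2}\sup_{B(z,Cr)}u$ for $r\ge1$. We write $G_\eta m=L^d\sum_zG_\eta(\cdot,z)m(z)$, where $G_\eta$ is the Green function killed on $\eta$.

A \emph{box} is a set $z+[0,1)^d$ with $z\in\Z^d$. Let $n_A(x,t)$ be the number of boxes meeting $A\cap B(x,t)$. Fix
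\[
\theta_0=d-2.8,\quad\theta_1=d-2.77,\quad\theta_2=d-2.75,\quad\theta=d-2.5,\quad\eps_0=10^{-3}.
\]
Put $b=L^\kappa$ and $K=b^{\eps_0}$, with a small $\kappa>0$ chosen in Lemma \ref{defect}. A vertex $x$ is \emph{light} for $A$ if
\[
|A\cap B(x,b)|\le L\quad\text{and}\quad n_A(x,t)\le Kt^{\theta_2}\ \text{ for all }t\ge1.
\]
It is \emph{nearly light} if this holds with $2K$ in place of $K$. In either case $e_A(x)\ge1/2$ unless $x\in A$. The set $A$ is \emph{$D$-porous} if every path in the graph of diameter at least $D$ contains a vertex light for $A$. Then $n_A(z,t)\le CK(D+1)^dt^{\theta_2}$ for all $z$ and $t\ge1$. These properties pass to subsets.

Let $D_k=0$ for $k\le\exp(\log^2L)$ and $D_k=\exp(\log^{2/3}k)$ otherwise. Our induction hypothesis $\mathbf H(N)$, for $N\ge L^2$, consists of two statements about the fresh walk from $0$.
\begin{itemize}
\item[(H1)] For $L^2\le k\le N$, the set $\gamma[0,k]$ is $D_k$-porous with probability at least $1-\exp(-\log^2k)$.
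\item[(H2)] For $\sqrt b\le k\le N$, all $z$ and all $r\ge1$,
\begin{align*}
\Pr[\gamma[k/2,k]\cap B(z,r)\ne\emptyset]&\le k^{\eps_0}r^{d-2}(\sqrt k+|z|)^{2-d},\\
\E|\gamma[k/2,k]\cap B(z,1)|&\le k^{\eps_0}(\sqrt k+|z|)^{2-d}.
\end{align*}
\end{itemize}
During the first $L^2$ steps, $e_{\gamma[0,n]}\ge1-CL^{2-d}$ off the path. So
\begin{equation}\label{base}
\text{the law of $\gamma[0,L^2]$ has density at most $1+C/L$ with respect to random walk.}
\end{equation}
Except with probability $\exp(-L^c)$, such a random walk visits each ball of radius $t\ge1$ at most $Kt^2$ times. Hence $\mathbf H(L^2)$ holds. \emph{We assume $\mathbf H(N)$ in all the lemmas below.}

Finally, we record a \emph{trial principle}. Suppose some visits to a set $U$ are declared trials, according to the past. Suppose that at each trial there is conditional probability at least $q$ of fewer than $m$ further visits to $U$ before a given stopping time. Then the probability of more than $jm$ trials before that time is at most $e^{-qj}$.

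\medskip
We first bound the influence of distant obstacles. A neighbor $y$ of $x$ is \emph{free} if $e_\eta(y)>0$, and $\osc_x$ denotes oscillation over the free neighbors.

\begin{lem}\label{grad}
Let $\eta$ be finite and $D$-porous, with $n_\eta(z,r)\le m_0r^{d-2-\beta}$ for all $z$ and $r\ge1$, where $m_0\ge1$ and $\beta\in\{3/4,1\}$. Let $t\ge C(D+1)$. Suppose that in $B(x,t)$ the function $u$ vanishes on $\eta$, is harmonic off $\eta$, and satisfies $|u|\le1$. Then $|u/e_\eta|\le2$ on the free neighbors of $x$, and
\[
\osc_x(u/e_\eta)\le C(D+m_0)t^{-\beta}\log t.
\]
\end{lem}

\begin{proof}
Start random walk $S$ at $y\sim x$ and stop it on $\eta$ or at a light vertex. It stops inside $B_0=B(x,D+C)$, and $e_\eta(y)$ is at least half the probability that it stops off $\eta$. Thus
\begin{equation}\label{bhp}
|u(y)|\le2e_\eta(y)\sup_{B_0}|u|.
\end{equation}
Let $h$ be harmonic in $B(x,t/2)$ and equal to $u$ outside. Let $\tau'$ be the exit time of this ball and $\tau$ the hitting time of $\eta$. Then
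\[
u(y)-h(x)e_\eta(y)=h(y)-h(x)-\E_y[h(S_\tau)-h(x);\tau<\tau']+h(x)\Pr_y[\tau'\le\tau<\infty].
\]
Take $y\in B_0$. For $r\ge C(D+1)$, the probability of hitting $\eta$ after reaching distance $r$ is at most $Cm_0r^{-\beta}$. Also $|h(z)-h(x)|\le C(1+|z-x|)/t$. Summing over dyadic distances bounds the right side by $C(D+m_0)t^{-\beta}\log t$. Now apply \eqref{bhp} to $u-h(x)e_\eta$.
\end{proof}

For a measure $m$ put $h_t(x)=t^{2-d}m(B(x,t))$. Sums over $t$ will be dyadic. If $m$ is supported at distance at least $C(D+1)$ from $x$, the lemma gives
\begin{equation}\label{pot}
\frac{G_\eta m}{e_\eta}\le C\sum_th_t(x),\qquad
\osc_x\frac{G_\eta m}{e_\eta}\le C(D+m_0)\sum_t\frac{\log t}{t^{\beta}}h_t(x)
\end{equation}
on the free neighbors of $x$.

Suppose next that a random path $(\eta_n)$ hits each $B(z,r)$, $r\ge1$, with probability at most $\Theta r^{d-2}(\ell+|z-x|)^{2-d}$, and visits $B(z,1)$ at most $\Theta(\ell+|z-x|)^{2-d}$ times on average. With $Z=\int(\ell+|z-x|)^{2-d}\,dm(z)$ we have
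\begin{equation}\label{max}
\Pr[\max_nh_t(\eta_n)\ge u]\le C\Theta Z/u,\qquad\E\sum_nh_t(\eta_n)\le C\Theta Zt^2.
\end{equation}
The first inequality is a union bound over the grid cubes of side $t$ whose triples have mass at least $ut^{d-2}$. The second is Fubini's theorem.

We compare the walk with past $A$ to a fresh walk $\eta$ with the same tip by means of
\[
\xi_n=e_{A\cup\eta[0,n]}/e_{\eta[0,n]}.
\]
When $\xi_n>0$ on the free neighbors of $\eta_n$, the next step multiplies the density of the first law with respect to the second by $\xi_n(\eta_{n+1})^\alpha/\E_n\xi_n(\eta_{n+1})^\alpha$. Here $\E_n$ is conditional expectation for the fresh walk. We abbreviate $\osc_{\eta_n}$ to $\osc$.

\begin{lem}\label{couple}
Suppose the tip is nearly light for $A$. Cut $[0,N]$ into intervals at the times $k_i=2^i\lfloor b/(4\sqrt d)\rfloor$, $i\ge0$. The walk with past $A$ can be coupled to a fresh walk, one interval at a time, so that the first failure occurs in the $i$-th interval with probability at most $Ck_i^{-c}$. Success in that interval means that the paths agree, that the total variation distances between their step laws sum to at most $Ck_i^{1/2-c}$, and, if $i\ge1$, that the paths stay at distance at least $k_i^c$ from $A$.
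\end{lem}

\begin{proof}
Use a maximal coupling in each interval, and put the tip at $0$. During the first interval the walk stays in $B(0,b/2)$. There $e_{A\setminus B(0,b)}$ is $1-O(Kb^{-3/4})$ and has gradient $O(Kb^{-7/4})$. The other obstacles change it by $O(L^{1-d})$ at unvisited vertices. So the total variation distances sum to $O(b^{-1/2})$.

Consider a later interval, ending at time $k$. We have $\xi_n=1-G_\eta m_n/e_\eta$, where $\eta=\eta[0,n]$ and $m_n$ gives mass at most $C$ to each box meeting $A$. Use \eqref{max} for the counting measure of these boxes. By (H2) we may take $\Theta=k^{\eps_0}$ and $\ell=\sqrt k$, and then $Z\le CKk^{-3/8}\le Ck^{\eps_0-3/8}$. For $t>Ck$ we simply have $h_t\le CKt^{-3/4}$.

Except with probability $Ck^{-c}$, therefore, the fresh path is $D_k$-porous, stays $k^{\eps_0/d}$ away from $A$, and has $\sum_th_t\le k^{-c}$ throughout the interval. Stop it when one of these conditions fails. By \eqref{pot} with $\beta=3/4$, and both parts of \eqref{max},
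\[
\E\sum_n(\osc\log\xi_n)^2\le Ck^{6\eps_0}Z\max_t\big(t^{-3/2}\min(t^2,k)\big)\le Ck^{-1/10}.
\]
Stop it also before this sum exceeds $k^{-1/20}$. The stopped laws then have relative entropy $O(k^{-1/20})$. Pinsker's inequality bounds the failure probability, and Cauchy--Schwarz bounds the sum of total variation distances.
\end{proof}

Call a set of points \emph{$\rho$-scattered} if their mutual distances are at least $\rho$ and each ball of radius $u\rho$, $u\ge1$, contains at most $Cu$ of them. By (H2) and \eqref{base}, the fresh walk visits $B(z,1)$ at most $C(1+|z|)^{2.01-d}$ times on average. Let $U$ be a union of balls of radius $w\in[1,\rho]$, one within $\rho/4$ of each point of a $\rho$-scattered set. Lemma \ref{couple} shows that from a nearly light tip
\begin{equation}\label{leave}
\Pr[\text{$U$ is visited at most $Cw^{2.01}$ times in the next $N$ steps}]\ge1/2.
\end{equation}

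We next show that the hypothesis implies much sharper estimates. Let $R\le N$ be large, and run the fresh walk up to time $\min(N,R^{C_0})$, where $C_0\ge1$ is any fixed exponent. Write $X\preceq Y$ if $X\le R^\eps Y$ for every $\eps>0$ and large $R$. An event holds \emph{w.o.p.}\ (with overwhelming probability) if its complement has probability less than any power of $R$. The thresholds for $R$ are independent of $L$ and $N$.

By Doob's inequality, such an event w.o.p.\ has overwhelming conditional probability at all times. Conditional estimates are asserted for \emph{typical} pasts, meaning before a stopping time that w.o.p.\ does not occur.

For a finite set $\eta$ with hitting time $\tau$, define the harmonic coordinate
\[
H_\eta(y)=y-\E_y[S_\tau-y;\tau<\infty]/e_\eta(y).
\]
For every $x$, the function $(H_\eta-x)e_\eta$ is harmonic off $\eta$ and vanishes on $\eta$. Write $H_n=H_{\eta[0,n]}$ and $\psi_n=(\osc(H_n-\mathrm{id}))^2$.

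\begin{lem}\label{diff}
There is $\sigma^2=\sigma^2(N)=1/3+O(L^{-c})$ with the following properties. Condition on a typical past with tip $x$. Let $\Delta$ be the displacement in the next $k\ge R^{c_0}$ steps, and $\Delta'$ its martingale part. Here $c_0>0$ is any fixed exponent, and $c$ does not depend on it.
\begin{itemize}
\item[(a)] W.o.p.\ $|\Delta|+|\Delta'|\preceq\sqrt k$, and the same bound holds at intermediate times.
\item[(b)] $\E\Delta=O(k^{1/2-c})$, $\ \E\,\Delta\otimes\Delta=\sigma^2k\,\mathrm{Id}+O(k^{1-c})$, and $\E|\Delta-\Delta'|^2\le C(L^{-c}+k^{-c})k$.
\item[(c)] $\Delta$ can be coupled with a centered Gaussian of covariance $\sigma^2k\,\mathrm{Id}$ so that they differ by at most $k^{1/2-c}$, except with probability $k^{-c}$.
\item[(d)] For $r\ge1$ and $j\ge0$, the probability of being in $B(z,r)$ at some time at least $j$ steps later is $\preceq r^{d-2}(1+\sqrt j+|z-x|)^{2-d}$. W.o.p.\ every ball of radius $r\ge1$ is visited $\preceq r^2$ times.
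\item[(e)] The sum of $\psi_n$ over the $k$ steps has mean at most $C(L^{-c}+k^{-c})k$. W.o.p.\ $|H_n-\mathrm{id}|\preceq1$ on the free neighbors of $\eta_n$.
\end{itemize}
\end{lem}

\begin{proof}
By (H1), w.o.p.\ the wait for a light tip is always $\preceq1$. Indeed, it is zero if the relevant $D$ is zero. Otherwise $L,D\preceq1$, and a self-avoiding path of $CL^dD^d$ steps has diameter at least $D$.

Couple the continuation to a second fresh walk as follows. Run each until its tip is light. Then couple both to a common auxiliary fresh walk by Lemma \ref{couple}, and start over if either coupling fails. Each attempt succeeds with probability at least $1/2$, and fails later than $k^{1/4}$ steps with probability at most $Ck^{-c}$. So, except with probability $k^{-c}$, the two walks have the same increments after initial segments of at most $k^{1/3}$ steps. By the bound on total variation distances, their accumulated drifts are also close. Hence
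\begin{equation}\label{mix}
(\Delta,\Delta')\text{ is within $k^{1/2-c}$ of its fresh counterpart, except with probability $k^{-c}$.}
\end{equation}
The fresh counterpart has mean zero by symmetry.

Suppose (a) holds with $k^g$ in place of $\sqrt k$, for some $g>1/2$ and every $c_0$. This is trivial for $g=1$. By \eqref{mix}, the conditional means are $\preceq k^{g-c}$. Cutting $k$ steps into pieces of length $k^{1/(1+c)}$ and using Azuma's inequality replaces $g$ by $(g+c/2)/(1+c)$. Iteration gives (a).

Let $a_k$ be the second moment matrix of $(\Delta,\Delta')$ for the fresh walk. By (a) and \eqref{mix}, the conditional mean is $O(k^{1/2-c})$ and the conditional second moment is $a_k+O(k^{1-c})$. Thus $a_{k+k'}=a_k+a_{k'}+O((k+k')^{1-c})$. Split both $k$ and $N$, by repeated halving, into pieces of length $\lfloor\sqrt k\rfloor$ and one remainder. With a smaller $c$ this gives
\begin{equation}\label{add}
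a_k/k=a_N/N+O(k^{-c}).
\end{equation}
Define $\sigma^2=\E|\eta_N-\eta_0|^2/(dN)$. Now (b) follows from lattice symmetry and from \eqref{base}, which identifies $a_L/L$ up to $O(L^{-c})$.

For (c), cut the steps into pieces of length $k^{1-c'}$ with $c'$ small, and replace the pieces by Gaussians one at a time. By (a) and (b), the mean of a test function of $\Delta/\sqrt k$ with three bounded derivatives changes by a negative power of $k$. Smoothing and Strassen's theorem give the coupling.

For (d), fix $\eps>0$ and assume $r\ge R^\eps$, enlarging $r$ if necessary. When the walk is at $y$ after $n$ further steps, put $\varrho^2=|y-z|^2+c_\eps(j-n)_++r^2$. The Laplacian of $\varrho^{2-d+\eps}$ is at most $-c\eps\varrho^{-d+\eps}$, which outweighs its time derivative if $c_\eps$ is small. Observe the walk at successive intervals of length $\varrho^{2-c'}$. By (a), (b) and Taylor's formula, $\varrho^{2-d+\eps}$ is a supermartingale until $\varrho\le2r$, up to negligible errors. This proves the hitting bound. With $j=r^2R^\eps$ and the trial principle, it gives the bound on visits.

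For (e), part (d) lets us use Lemma \ref{grad} with $\beta=1$ and $m_0\preceq1$, because $d\ge5$. It also gives $|\E_y[S_\tau-y;\tau<\infty]|\preceq1$ for all $y$ within polynomial distance of the path. By \eqref{bhp}, $|H_n-\mathrm{id}|\preceq1$ at the tip. Even on atypical paths it is at most $C(n+1)$, by the maximum principle.

Now delete the part of $\eta$ outside $B(\eta_n,t)$. On $B(\eta_n,t/2)$ this changes $e_\eta$ by $\preceq1/t$ and $(H_\eta-\eta_n)e_\eta$ by $\preceq1$. By Lemma \ref{grad} it changes $\psi_n$ by $\preceq1/t$. In the successful coupling above, the two pasts agree within distance $k^c$ of the tips after $\sqrt k$ steps. So the conditional mean of $\sum\psi_n$ is within $O(k^{1-c})$ of its fresh mean. The fresh mean therefore satisfies \eqref{add}. Finally, $\psi_n\le L^{-1}$ for $n\le L$.
\end{proof}

We now run a fresh walk $\eta$ near an arbitrary past $A$ and keep track of the density. Put
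\[
\delta=R^{-c_1},\qquad\lambda=\delta^{-2/5},\qquad1+\chi=(d-2)/\theta,
\]
so that $0<\chi\le1/5$. A \emph{leg} of scale $s\ge R^{c_0}$ consists of $s^2$ steps beginning at a stopping time. We take $c_1$ so small in terms of $c_0$ that all errors $s^{-c}$ from Lemma \ref{diff} are below $\delta^3$. A leg starting at $x$ is \emph{transparent} if, for $1\le r\le5\lambda s$, the set $A\cap B(x,r)$ can be covered by balls of radii $r_i\ge1$ with
\begin{equation}\label{transp}
\sum_i(r_i/r)^{d-2}\le C\big(\delta\max(1,r^2/s^2)\big)^{1+\chi}.
\end{equation}
Its \emph{field} is $f=e_{A\cup(\eta\setminus B(x,\lambda s))}$, where $\eta$ is the path so far. Suppose $f\le F$ on $B(x,4\lambda s)$, and fix a large exponent $C_1$. The leg is \emph{void} if $f(x)<R^{-C_1}F$.

\begin{lem}\label{leg}
For a transparent leg with a typical past,
\begin{equation}\label{harn}
\sup_{B(x,2\lambda s)}f\le C(f(x)+R^{-C_1}F).
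\end{equation}
If the leg is not void, there are a vector $v$ and a traceless form $Q$, determined by the past, with $|v|\le C/(\lambda s)$ and $\|Q\|\le C/(\lambda s)^2$, such that
\[
W=\Big|\log\frac{f(x+\Delta)}{f(x)}-v\cdot\Delta-Q(\Delta)+\tfrac12(v\cdot\Delta)^2\Big|+\sum_n\big(\osc(\log\xi_n-v\cdot H_n)\big)^2
\]
satisfies $\E\min(W,1)\le\delta^{1+\chi/2}$. Here $\Delta$ is the displacement of the leg, the sum is over its steps, and $W=\infty$ if a logarithm is undefined.
\end{lem}

\begin{proof}
By \eqref{transp} and Lemma \ref{diff}(d), random walk from $x$ hits the obstacles defining $f$ inside $B(x,4\lambda s)$ with probability at most $\delta^{1/5}$. Let $F(r)=\sup_{B(x,r)}f$, and take radii $r<r'$ in $[2\lambda s,3\lambda s]$ with $r'-r\ge c\lambda s$. Run random walk from $x$ for about $(\lambda s)^2$ steps, killing it on leaving $B(x,r')$. The heat kernel lower bound and the sub-mean-value inequality give
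\[
f(x)\ge cF(r)-\delta^{1/5}F(r').
\]
A bounded number of iterations proves \eqref{harn}.

Assume the leg is not void, and divide all escape probabilities involving $A$ by $f(x)$. Put $s'=s\delta^{-\chi/20}$ and $\zeta=\delta^{1+3\chi/4}$. In $B(x,\lambda s)$ write $f=h-Gm$, with $h$ harmonic and $m$ the mass of $f$ there. By \eqref{harn}, $r^{2-d}m(B(x,r))$ obeys the bound in \eqref{transp}. Let $m'$ be the restriction of $m$ to $B(x,2s')$, so that $\int|z-x|^{2-d}dm'\le\zeta$. Apply \eqref{taylor} to $h$ and to each dyadic shell of $m-m'$. Summing gives $v$ and $Q$ of the stated sizes with
\begin{equation}\label{fexp}
f(x+y)=1+v\cdot y+Q(y)-Gm'(x+y)+O(\zeta),\qquad|y|\le s'.
\end{equation}

Define $h_t$ using $m'$, and let $\bar h=\max_n\sum_th_t(\eta_n)$. By Lemma \ref{diff}(d) and \eqref{max},
\begin{equation}\label{haz}
\E\min(\bar h,1)\preceq\zeta,\qquad\E\sum_n\sum_tt^{-2}h_t(\eta_n)\preceq\zeta.
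\end{equation}
By \eqref{transp}, the probability that the leg comes within $C(D+1)$ of $A$ is also $\preceq\zeta$, where $D\preceq1$ is the porosity parameter. So we may assume that it does not, that $\bar h$ is less than a small constant, and that the leg has diameter $\preceq s$. Then \eqref{fexp} bounds the first term of $W$ by $C(\zeta+\bar h)$.

For the second term fix $n$, and write $\eta=\eta[0,n]$ and $u=e_{A\cup\eta}\le f$. Let $m_n\le m'$ be the mass of $u$ on $(A\setminus\eta)\cap B(x,2s')$. The function
\[
w=u+G_\eta m_n-\big(1+v\cdot(H_n-x)\big)e_\eta
\]
vanishes on $\eta$ and is harmonic on $B(x,s')\setminus\eta$. Averaged over $B(x,s')$, the probability of hitting $\eta$ is $\preceq1/s$, and by \eqref{harn} so is $f-u$. Hence \eqref{fexp} shows that the average of $|w|$ is $O(\delta^{3/4})$. Since $|w|$ is subharmonic, the same bound holds pointwise on $B(x,s'/2)$. Lemma \ref{grad}, \eqref{pot} and Lemma \ref{diff}(e) now give
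\[
\osc(\log\xi_n-v\cdot H_n)\preceq\frac{(\delta^{1/3}+\bar h)\delta^{2/5}+\delta^{3/4}}{s}+\sum_t\frac{h_t(\eta_n)}t .
\]
Square, sum over the $s^2$ steps, and use \eqref{haz}.
\end{proof}

Call a leg \emph{regular} if it is void or $W\le\delta^{\chi/4}$. A transparent leg is irregular with conditional probability at most $\delta^{1+\chi/4}$.

\begin{lem}\label{route}
Fix $\eps>0$ and $C_2$, and take $C_1=3C_2+4$. Consider an adapted sequence of at most $\delta^{-1-\chi/10}$ consecutive transparent legs, with a common bound $F$. Let $f_{\rm start}$ be the first field at the starting point and $f_{\rm end}$ the last field at the endpoint. Let $E$ be an event, determined by the end of the last leg, on which all legs are regular and $f_{\rm end}\ge e^{-\Lambda'}F$. Assume $\Pr[E]\ge e^{-\Lambda}$ and $0\le\Lambda,\Lambda'\le C_2\log R$.

Then, for large $R$ and $L$, there is a subset of $E$ of probability at least $e^{-\Lambda}/2$ on which these legs multiply the density by at least
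\[
c\,(f_{\rm end}/f_{\rm start})^\alpha\exp\big(-(4\alpha(\alpha-1)_++\eps)(\Lambda+\Lambda')\big).
\]
\end{lem}

\begin{proof}
We may assume any event that holds w.o.p. Summing over the non-void legs $j$ and their steps $n$, put
\[
Y=\sum_n\big(\log\xi_n(\eta_{n+1})-\E_n\log\xi_n(\eta_{n+1})\big),\quad Y'=\sum_jv_j\cdot\Delta_j,\quad V=\sigma^2\sum_j|v_j|^2s_j^2 .
\]
A sum of adapted terms in $[0,R^{-c}]$ is w.o.p.\ within a factor $1\pm\eps$, and an additive $1$, of the sum of their conditional means. So on $E$ we have $\sum W_j\le C$ and $\sum(v_j\cdot\Delta_j)^2=(1+O(\eps))V+O(1)$. Since the $Q_j$ are traceless, Lemma \ref{diff}(b) and Azuma's inequality give $|\sum Q_j(\Delta_j)|\le1$.

The obstacles defining two successive fields differ only by parts of $\eta$ far from the point where the legs meet. By \eqref{harn} and Lemma \ref{diff}(d), the two fields at that point have ratio $1+O(\delta^2)$ if neither leg is void. If just the earlier leg is void, both are $O(R^{-C_1}F)$. Thus, over any run of non-void legs,
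\begin{equation}\label{ito}
\text{the change in }\log f=Y'-(1+O(\eps))V/2+O(1),
\end{equation}
with the sums restricted to that run.

By Lemma \ref{diff}(a,b), $\exp(Y'/2-(1+\eps)V/8)$ is a supermartingale up to a bounded factor. If a void leg occurs on $E$, then $\log f$ must rise by $(C_1-C_2)\log R-C$ after the last one. By \eqref{ito} and a union bound over its index, this has probability at most $CR^{1-(C_1-C_2)/2}\le e^{-\Lambda}/10$. So assume no leg is void. Except with probability $e^{-\Lambda}/10$ we have $Y'/2-(1+\eps)V/8\le\Lambda+C$. Together with \eqref{ito} this gives
\begin{equation}\label{V}
V\le(8+C\eps)(\Lambda+\Lambda')+C.
\end{equation}

Next, $Y'-Y$ is the sum of $\sum v_j\cdot(\Delta_j-\Delta_j')$ and a martingale whose increments are at most $\osc(\log\xi_n-v_j\cdot H_n)+|v_j|\sqrt{\psi_n}$. By Lemma \ref{diff}(b), the first sum has conditional variance at most $\eps^2V$. By Lemma \ref{diff}(e), the squares of the increment bounds for the second add up to at most $\eps^2V+C$. Use the exponential supermartingales with parameter $1/\eps$. Except with probability $e^{-\Lambda}/10$, they give
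\[
Y\ge Y'-C\eps(V+\Lambda)-C.
\]
The same estimates give $\langle Y\rangle\le(1+C\eps)V+C$ for the predictable quadratic variation.

On regular legs $\osc\log\xi_n\le\delta^c$. Hence the logarithm of the density factor is at least $\alpha Y-(1+\eps)\alpha^2\langle Y\rangle/2$. By \eqref{ito}, this is at least
\[
\alpha\log(f_{\rm end}/f_{\rm start})-\tfrac12\alpha(\alpha-1)V-C\eps(V+\Lambda)-C.
\]
Insert \eqref{V} and rename $\eps$.
\end{proof}

We come to the main lemma, the escape estimate described in the introduction. Let $a=R^{c_2}$, where $c_2>0$ is small. Define
\[
\kk(y)=(a^2+|y|^2)^{-\theta/2},\qquad p=1+\frac{d-4}{20}+\frac1{200}.
\]
Since $\theta<d-2$, the Laplacian of $-\kk$ is comparable to $(a+|y|)^{-\theta-2}$, and so it controls all second derivatives of $\kk$. For large $a$, the function $\kk$ is also superharmonic on the graph. Let $\Cc(z)$ be the union of the boxes within $\ell^\infty$-distance $a$ of $z$.

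\begin{lem}\label{escape}
There are $C,C_3$, independent of $c_2$, such that the following holds when $R\ge K^{1/d}$ and $R^{C_3}\le N$. Let $A$ be a path with at least one step and with tip $x$, and suppose $n_A(x,t)\le(2t)^{\theta_1}$ for $t\ge R^4$. Let $\Phi=1-\kk*\nu$, with $\nu$ a finite positive measure. Assume that $\Cc(z')$ is disjoint from $A\setminus\{x\}$ whenever $\Phi(z')>0$, and that $x\in\Cc(z)$ for some $z$ with $\Phi(z)\ge\mu\ge R^{-10}$.

Then with probability at least $a^{-C}\mu^p$ the walk with past $A$ does the following. It reaches a time at which its tip is nearly light for the entire past. Until then it stays in $B(x,R^{C_3})$ and visits each ball of radius $w\ge1$ at most $aw^2$ times.
\end{lem}

\begin{proof}
We construct an event for a fresh walk from $x$, and bound both its probability and the density on it. By \emph{depth} we mean $\ell^\infty$-distance to the complement of $\Cc(z)$. Note that $\Phi\le e_A$ by the maximum principle.

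\emph{The first steps.} Let $\bar e$ be the average of $e_A$ over the box of $x$. Within bounded distance of $x$, harmonicity gives $e_A\ge c\bar e$ on $\Cc(z)\setminus\{x\}$. It also gives $e_A\le C\bar e$ at depth at least $1/3$, because each neighbor of such a vertex is adjacent to a positive fraction of the nearby vertices of $\Cc(z)$. Adding boundedly many such vertices to $A$ changes the other values by $O(L^{-d}\bar e)$.

Require the first two steps to reach depths at least $2/3$ and $4/3$. Require the walk then to stay at depth at least $4/3$ and to reach a large constant depth $t_0$ within $t_0^2$ steps. By \eqref{base} this has probability at least $t_0^{-C}$. The first step has density at least $c\bar e^\alpha$. At the second step, the average of $e_A^\alpha$ over the neighbors is at most $C\bar e^{\min(\alpha,1)}$, by Jensen's inequality and $e_A\le1$. The remaining steps cost a constant. So the density is at least
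\begin{equation}\label{first}
c\,\bar e^{\,\alpha+(\alpha-1)_+}.
\end{equation}
By Harnack's inequality, $e_A\le a^C\bar e$ on $B(z,3a/4)$.

\emph{Reaching the middle.} On $B(z,a)$ the Laplacian of $\Phi$ is comparable to its value $\omega\ge0$ at $z$, and the second derivatives are $O(\omega)$. Hence $\Phi$ exceeds $\Phi(z)+c(a|\nabla\Phi(z)|+a^2\omega)$ somewhere in $B(z,a/2)$. It follows that $\Phi\ge\mu$ on a ball $B_*\subset B(z,3a/4)$ of radius $ca$. In particular $\bar e\ge a^{-C}\mu$.

We reach $B_*$ through depths $t_{i+1}=t_i^{1+c'}$, chosen so that the last is of order $a$. At stage $i$, use Lemmas \ref{diff}--\ref{route} with $t_i$ in place of $R$ and $c_0=1/2$. Take about $t_i^{2c'}/\delta$ legs of scale $t_i\sqrt\delta$. Require the walk to stay at depth at least $t_i/2$ and within distance $Ct_{i+1}$ of its start, and to end at depth between $t_{i+1}$ and $2t_{i+1}$. At the last stage require it to end in $B_*$.

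These legs are transparent, as they see no point of $A$. Brownian motion meets the requirements, with room to spare, with probability at least $t_i^{-Cc'}$. If $c'$ is small compared with $c_1\chi$, this outweighs the coupling errors of Lemma \ref{diff}(c) and the chance of an irregular leg. Inductively, the event constructed up to stage $i$ has probability at least $t_i^{-C}$, even after halving it at each stage.

In Lemma \ref{route} let $F$ be the supremum of $e_A$ over the $4\lambda s$-neighborhood of the allowed region. We claim that each field is at least $e_A/2$ along its leg. Let $y$ be on the leg, let $y'\neq x$ be a point of $\eta$ among the obstacles defining the field, and let $\varrho$ be the smaller of $|y-y'|$ and the depth of $y'$. Harnack's inequality and the maximum principle give
\[
e_A(y')\,\Pr_y[\text{hit $y'$ before $A$}]\le CL^{-d}\varrho^{2-d}e_A(y).
\]
Stage $j\le i$ contributes $O(t_j^{2+2c'})$ such points, with $\varrho\ge ct_j^{1-c_1}$. Summing proves the claim. Thus $f_{\rm end}\ge t_i^{-C}F$, and stage $i$ multiplies the density by at least $t_i^{-C}$. Altogether we reach $B_*$ on an event of probability at least $a^{-C}$, with a further density factor of at least $a^{-C}$.

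\emph{Choosing the remaining legs.} Return to the parameter $R$, with $R^{c_0}=\sqrt a$ and $F=1$. Let $T$ be a large fixed power of $R$, and put
\[
\varphi=(\Phi_+)^{1+1/\log R}.
\]
Let $\Nn_s$ be a centered Gaussian of covariance $\sigma^2s^2\,\mathrm{Id}$. When the walk is at $x'$ with $\Phi(x')>0$, let $s^2$ be the least integer in $[a,T^2]$ with
\begin{equation}\label{gain}
\E\varphi(x'+\Nn_s)\ge(1+\delta)\varphi(x'),
\end{equation}
and run a leg of scale $s$. If there is no such integer, run one last leg of scale $s=T$.

To check transparency, translate $x'$ to $0$ and set
\[
I=\int\min\Big(1,\frac{s^2}{(a+|u|)^2}\Big)\kk(u)\,d\nu(u),\qquad g=\int_{a+|u|>s}\nabla\kk(u)\,d\nu(u).
\]
The bounds on the derivatives of $\kk$, applied to each charge, give
\begin{equation}\label{smooth}
\E\Phi(\Nn_s)-\Phi(0)\ge cI,\qquad\E|\Phi(\Nn_s)-\Phi(0)-g\cdot\Nn_s|\le CI,
\end{equation}
and, for every $y$,
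\begin{equation}\label{point}
\Phi(y)=\Phi(0)+g\cdot y-\int_{a+|u|\le3|y|}\kk(y-u)\,d\nu(u)+O\big((1+|y|^2/s^2)I\big).
\end{equation}
The ball $B(0,a/2)$ misses $A$, so a leg of the smallest scale is transparent. Otherwise \eqref{gain} fails at the preceding integer. Then convexity of $t\mapsto t_+^{1+1/\log R}$ and \eqref{smooth} give
\[
I\le C\delta\Phi(0),\qquad|g|s\le C\sqrt{\delta\log R}\;\Phi(0).
\]

Let $a/2\le r\le5\lambda s$, and let $\nu'$ be the restriction of $\nu/\Phi(0)$ to $B(0,3r)$. Its total mass is $M\le C\delta r^\theta\max(1,r^2/s^2)$. Since $\Phi\le0$ on $A$, \eqref{point} shows that $\kk*\nu'\ge1/2$ on $A\cap B(0,r)$. Each point $y$ of this set therefore has a radius $r_y\ge a$ with
\[
\nu'(B(y,r_y))\ge cM^{-\chi}r_y^{d-2},
\]
for otherwise a dyadic sum would give $\kk*\nu'(y)<1/2$. Vitali's lemma yields a cover with $\sum r_i^{d-2}\le CM^{1+\chi}$. This is \eqref{transp}.

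\emph{The probability of completing the legs.} Put $\mathcal M=\Phi(0)+I+|g|s$. By \eqref{smooth}, $\E\Phi_+(\Nn_s)\ge c\mathcal M$. By \eqref{point}, w.o.p.\ $\Phi(\Delta)\preceq\mathcal M$. Thus $\varphi(\Delta)\preceq\E\varphi(\Nn_s)$.

Couple $\Delta$ and $\Nn_s$ by Lemma \ref{diff}(c). On the successful event, $|\Phi(\Delta)-\Phi(\Nn_s)|$ has mean $\preceq s^{-c}\mathcal M$. Indeed, charges with $a+|u|\ge sR^\eps$ are handled by Taylor's formula. For any other charge, use the gradient bound on $\kk$ outside $B(u,s^{1-c''})$, with $c''$ small. Landing inside that ball contributes $\preceq s^{-\theta-c''/2}$, by Lemma \ref{diff}(d).

Irregular legs have probability at most $\delta^{1+\chi/4}$. So, when \eqref{gain} holds and $c_1$ is small,
\[
\E[\varphi(x'+\Delta);\text{ the leg is regular}]\ge(1+\delta/2)\varphi(x').
\]
Kill the walk at an irregular leg, or when a leg ends in $\{\Phi\le0\}$. We have $\varphi\le1$ everywhere and $\varphi\ge c\mu$ on $B_*$. By optional stopping, the walk starts its last leg within $\delta^{-1}\log^2R$ legs with conditional probability at least $c\mu$.

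\emph{The last leg.} W.o.p.\ the walk stays in $B(x,R^2T)$. Let $x''$ be its final position. For $1\le t\le R^2T$, Lemma \ref{diff}(d) gives
\[
\E\,n_A(x'',t)\preceq(t/T)^{d-2}(R^2T)^{\theta_1},
\]
conditionally on the start of the last leg. Recall that $\theta_1<\theta_2$ and that $T$ is a large power of $R$. With probability at least $1/2$, therefore, the last leg is regular, $x''$ is at distance at least $T^{1/(2d)}\ge Rb$ from $A$, and $n_A(x'',t)\le Ct^{\theta_2}$ for all $t\ge1$. In particular $f_{\rm end}\ge1/2$. By porosity, some vertex of $\eta$ at distance $\preceq1$ from $x''$ is light for $\eta$. That vertex is nearly light for $A\cup\eta$. The bound on visits holds w.o.p.

Apply Lemma \ref{route} with $e^{-\Lambda}=a^{-C}\mu$, $\Lambda'=\log2$ and $\eps=1/200$. Since $f_{\rm start}\le a^C\bar e$, the factor $(f_{\rm end}/f_{\rm start})^\alpha$ cancels the factor $\bar e^\alpha$ in \eqref{first}, up to $a^{-C}$. Multiplying the probability by the density gives
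\[
a^{-C}\mu^{1+(4\alpha+1)(\alpha-1)_++1/200}.
\]
The exponent is at most $p$, because $(4\alpha+1)(\alpha-1)_+\le5\alpha(\alpha-1)_+\le(d-4)/20$.
\end{proof}

It remains to recover porosity. Say that $x\in\Z^d$ is \emph{$R$-good} for $A$ if $n_A(x,t)\le t^{\theta_1}$ for all $t\ge R$. Let $R_0=K^{1/d}$ and $R_{i+1}=R_i^2$. For $i\ge1$, call $x$ a \emph{defect of type $i$} if it is $R_i$-good but not $R_{i-1}$-good. Call it a \emph{defect of type $0$} if it is $R_0$-good and $x+[-2b,2b]^d$ contains more than $L$ points of $A$. If a vertex is not light, then a nearest point of $\Z^d$ is a defect. The \emph{size} of a defect of type $i$ is $\rho_i=R_i^{C_4}$, where $C_4>C_3$ is so large that $\rho_0\ge b^2$.

\begin{lem}\label{defect}
Suppose $\rho_i\le N$ and $x_1,\dots,x_m$ are $\rho_i$-scattered. The probability that for some $n\le N+1$ they are all defects of type $i$ for $\gamma[0,n]$ is at most $\exp(-m\rho_i^c)$.
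\end{lem}

\begin{proof}
We ignore time $0$, so that at most $N$ steps follow any trial.

First let $i=0$. Declare a trial at each visit to a cube $x_l+[-2b,2b]^d$ that contains at most $L/2$ points of the past, provided $x_l$ is still $R_0$-good. Let $u$ be the escape probability from the part of the past outside the cube. It is harmonic in the cube and $u(x_l)\ge1/2$, so $u\ge b^{-C}$ throughout the cube. At unvisited vertices it differs from the true escape probability by $O(L^{1-d})$. At depth $t\ge4/3$ in the cube, $\osc\log u\le C/t$.

With probability at least $b^{-C}$, random walk does the following. It reaches depth $4/3$ in two steps and never returns to a smaller depth. It reaches $B(x_l,1)$, spending at most $Ct^2$ steps at depth below $t$, for each $t$. It avoids visited vertices, and visits each ball of radius $t\ge1$ at most $Kt^2$ times.

Along such a path the first two steps have density at least $b^{-C}$, and the later squared oscillations sum to $O(\log b)$. By Azuma's inequality, the density is at least $b^{-C}$ on half of this event. So our walk reaches a nearly light tip within $Cb^2$ steps with probability at least $b^{-C}$. By \eqref{leave} and the trial principle, $mL/3$ trials have probability at most $\exp(-mL/b^C)$. We choose $\kappa$ so that $b^C\le\sqrt L$.

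Now let $i\ge1$ and $R=R_{i-1}$. Build a measure $\nu$ along the walk, starting from zero. At time $n$, with $\Phi=1-\kk*\nu$, put
\[
\mu_n=\sup\{\Phi_+(z):\gamma_n\in\Cc(z)\}.
\]
Then add to $\nu$ an atom of mass $Ca^\theta\mu_n$ at $\gamma_n$, with $C$ large enough to make $\Phi\le0$ at all these $z$. Thus $\mu_n=0$ except at first visits to boxes, and $\kk*\nu\ge1$ on the path.

Put $w_0=a^{C_5}$. We will take $C_5$ large and then $c_2$ small. If $x$ is a defect of type $i$, we claim that
\begin{equation}\label{heavy}
\nu(B(y,w))\ge w^{\theta_0}\quad\text{for some $y\in\Z^d\cap B(x,2R^2)$ and dyadic $w\in[w_0,R^3]$.}
\end{equation}
Suppose not, and take a point $y'$ of the path in $B(x,R^2)$. Charges at distances between $w_0$ and $R^3/4$ contribute at most $Cw_0^{\theta_0-\theta}$ to $\kk*\nu(y')$. Those further away contribute at most $Ca^\theta R^{3(\theta_1-\theta)}$, since $x$ is $R^2$-good. Both are small, so $\nu(B(y',w_0))\ge1$. Hence for $R\le t\le R^2$,
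\[
n_\gamma(x,t)\le Cw_0^d\,\nu(B(x,2t))\le Cw_0^dt^{\theta_0}\le t^{\theta_1}.
\]
So $x$ is $R$-good, a contradiction.

There are at most $R^{Cm}$ choices of the balls in \eqref{heavy} for $x_1,\dots,x_m$. At least $m'=cm/\log R$ of them share a radius $w$. Let $U$ be their union. Each ball meets $O(w^d)$ boxes, so the times with $\mu_n<ca^{-\theta}w^{-2.8}$ account for less than half of $\nu(U)$. Therefore, for some dyadic $\mu\ge ca^{-\theta}w^{-2.8}$, there are at least
\[
\frac{c\,m'w^{\theta_0}}{a^\theta\mu\log R}
\]
visits to $U$ with $\mu_n>\mu$.

Fix the balls and $\mu$, and declare such a visit a trial if the corresponding $x_l$ is still $R^2$-good. By Lemma \ref{escape} and \eqref{leave}, each trial has probability at least $a^{-C}\mu^p$ of being followed by fewer than $w^{2.02}$ visits to $U$. The trial principle bounds the probability of so many trials by
\[
\exp\big(-m\,a^{-C}w^{\theta_0-2.02-2.8(p-1)}\big).
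\]
The exponent of $w$ equals $0.86(d-4)-0.834$, which is at least $0.026$. The constant $C$ does not depend on $C_5$ or $c_2$. For large $C_5$ the bound is thus at most $e^{-ma}$, and this absorbs the union bounds.
\end{proof}

\begin{lem}\label{close}
$\mathbf H(N+1)$ holds.
\end{lem}

\begin{proof}
Part (H2) follows from Lemma \ref{diff}(d) with $R=N$, since the extra step has length at most $\sqrt d$.

For (H1), let $D=D_{N+1}$. Stop the walk at time $N+1$ or when it first fails to be $D$-porous, and consider the defects of the stopped path. They all lie within $CN$ of the origin. Before the walk is stopped, the wait for a light tip is at most $N^{o(1)}$. Apply \eqref{leave} and the trial principle to a ball of radius $t\ge N^{1/(2C_4)}$. As $\theta_1>2.01$, the ball receives more than $t^{\theta_1}$ visits with probability at most $\exp(-t^c)$. So we may assume that all defects have size at most $N$.

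If $D=0$, then $N\le\exp(\log^2L)$. By Lemma \ref{defect}, the probability that any defect exists is at most $N^C\exp(-L^c)$, which suffices.

Let $D>0$. Call $(x,\rho)$ \emph{crossed} if a path of non-light vertices joins $B(x,\rho)$ to the complement of $B(x,2\rho)$. We take $x$ in a grid of mesh $\rho/(100\sqrt d)$. If porosity fails, some $(x,D/10)$ is crossed, and we grow a binary tree from it. A crossed pair $(x,\rho)$ is a leaf if $B(x,3\rho)$ contains a defect of size at least $\rho/20$. Otherwise we give it two crossed children of scale $\rho/20$, centered near points of the crossing at distances $5\rho/4$ and $7\rho/4$ from $x$. The tree is finite because every defect has size at least $\rho_0$.

The probability that the root is a leaf is at most $N^C\exp(-D^c)$. Otherwise mark one defect for each leaf. A leaf of scale $\rho$ has a defect of size in $[\rho/20,\rho)$, since its parent is not a leaf. Thus the marked defects of type $i$ are $\rho_i$-scattered. Let $m_i$ be their number. By Lemma \ref{defect}, a given marked tree occurs with probability at most
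\[
\min_ie^{-m_i\rho_i^c}\le\exp\Big(-\sum_i2^{-i-1}m_i\rho_i^c\Big)\le\prod_{\rm leaves}e^{-2\rho^{c'}}
\]
for a small $c'\le\log2/\log20$. For such $c'$ we have $\sum_{\rm leaves}\rho^{c'}\ge(D/10)^{c'}$. Given the root, there are at most $C^m$ trees with $m$ leaves, and at most $C\rho^d$ marks for a leaf of scale $\rho\ge\rho_0$. One factor $e^{-\rho^{c'}}$ per leaf pays for these choices. The total probability is therefore at most $N^C\exp(-D^c)$, far below $\exp(-\log^2(N+1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For large $L$, induction gives $\mathbf H(N)$ for every $N\ge L^2$. By \eqref{add}, $\sigma^2(N)$ converges at a polynomial rate to a limit $\sigma^2=1/3+O(L^{-c})>0$. This gives the second moment.

Cut the first $n$ steps into about $n^{c'}$ pieces of equal length, with $c'$ small. Couple the pieces successively to independent Gaussians by Lemma \ref{diff}(c). With probability $1-o(1)$ all the couplings succeed, and their errors sum to $o(\sqrt n)$. By Lemma \ref{diff}(a), each piece also has diameter $o(\sqrt n)$. This proves convergence on $[0,1]$, and hence on every bounded interval.
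\end{proof}

\end{document}
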